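\documentclass[10pt]{article}
\usepackage{latexsym}
\usepackage{amssymb}
\usepackage{amsthm,amsmath}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\title{Paouris' inequality for random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Paouris' inequality to the operator norm of a centered
log-concave random $n\times N$ matrix $X$ with arbitrary dependence
between the entries: for every $p\geq 1$,
\[
(\E\|X\|^p)^{1/p}\leq C\Big(\sigma(X)+v(X)\log^{3/2}(n+N)
+\sup_{|x|=|y|=1}(\E|\langle Xx,y\rangle|^p)^{1/p}\Big),
\]
where $\sigma(X)$ and $v(X)$ are determined by the covariance of $X$.
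If $X$ is isotropic and $n\leq N$, then with high probability all its
singular values are within $C\sqrt n$ of $\sqrt N$. This removes the
independence assumption from the covariance theorem of Adamczak,
Litvak, Pajor and Tomczak-Jaegermann. For Gaussian matrices the method
gives the improved noncommutative Khintchine inequality with the
optimal logarithm,
\[
\E\|X\|\leq C\big(\sigma(X)+v(X)\sqrt{\log(n+N)}\big).
\]
\end{abstract}

\section{Introduction}

Let $X$ be a real random $n\times N$ matrix. We write $\|\cdot\|$ for the
operator norm, and $|\cdot|$ both for the Euclidean norm of a vector and
for the Hilbert--Schmidt norm of a matrix. We call $X$ {\em log-concave}
if its law on $\R^{nN}$ has a log-concave density on some affine
subspace, and {\em isotropic} if its entries are centered, uncorrelated
and of variance one. The letters $C,c$ stand for positive absolute
constants, which may change from line to line.

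One of the main applications of Paouris' inequality \cite{Pa} is the
following theorem from \cite{ALPT1,ALPT2}. It answered the question of
Kannan, Lov\'asz and Simonovits on the number of samples needed to
estimate the covariance of a convex body.

\begin{theorem}
\label{theorem:alpt}
Let $n\leq N$. If the columns of $X$ are independent isotropic
log-concave vectors, then with probability at least $1-2\exp(-c\sqrt n)$,
\[
\|N^{-1}XX^T-I\|\leq C\sqrt{n/N}.
\]
\end{theorem}

Paouris' inequality itself needs no independence. In the form proved in
\cite{short}, it bounds the $p$-th moment of the Euclidean norm of any
log-concave vector by the sum of its mean and the weak $p$-th moment.
Zhang \cite{Zh} has recently extended this to all norms. For the
operator norm his theorem states that, for log-concave $X$ and $p\geq1$,
\begin{equation}
\label{eq:zhang}
(\E\|X\|^p)^{1/p}\leq \E\|X\|+Cs_p(X),\qquad
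s_p(X)=\sup_{|x|=|y|=1}(\E|\langle Xx,y\rangle|^p)^{1/p}.
\end{equation}
The mean of the Euclidean norm can be read off from the covariance. For
the operator norm, estimating the mean is the main difficulty, and it is
the subject of this paper. For centered $X$ put
\[
\sigma(X)^2=\max\big(\|\E XX^T\|,\|\E X^TX\|\big),\qquad
v(X)^2=\sup_{|M|=1}\E\,(\Tr M^TX)^2 .
\]
Thus $v(X)^2$ is the largest eigenvalue of the covariance of the entries.
An isotropic matrix has $\sigma(X)^2=\max(n,N)$ and $v(X)=1$.

\begin{theorem}
\label{theorem:main}
For every centered log-concave random $n\times N$ matrix $X$ and every
$p\geq1$,
\[
(\E\|X\|^p)^{1/p}\leq C\big(\sigma(X)+v(X)\log^{3/2}(n+N)+s_p(X)\big).
\]
\end{theorem}

The left-hand side is at least $c(\sigma(X)+s_p(X))$, since
$\sigma(X)^2\leq\E\|X\|^2\leq C(\E\|X\|)^2$ by log-concavity. So whenever
$v(X)\log^{3/2}(n+N)\leq\sigma(X)$ we obtain the equivalence
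$(\E\|X\|^p)^{1/p}\sim\sigma(X)+s_p(X)$, as for vectors. In the isotropic
case more is true.

\begin{theorem}
\label{theorem:isotropic}
Let $X$ be an isotropic log-concave random $n\times N$ matrix, $n\leq N$.
Then for every $t\geq1$,
\[
\PP\big(\|(XX^T)^{1/2}-\sqrt N\,I\|\geq Ct\sqrt n\big)\leq\exp(-t\sqrt n).
\]
In particular, the conclusion of Theorem~\ref{theorem:alpt} holds for $X$.
\end{theorem}

Gaussian matrices show that the order $\sqrt n$ is optimal. The bound
$\E\|X\|\leq C(\sqrt n+\sqrt N)$ was known for independent columns
\cite{ALPT1} and for unconditional matrices \cite{chevet}. For a general
isotropic matrix, the Gaussian comparison of Eldan and Lehec \cite{EL}
and the matrix Poincar\'e inequalities of \cite{ABY,HuT} both lose a
logarithmic factor.

Our last theorem concerns the Gaussian case.

\begin{theorem}
\label{theorem:gauss}
For every random $n\times N$ matrix $X$ with centered jointly Gaussian
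entries,
\[
\E\|X\|\leq C\big(\sigma(X)+v(X)\sqrt{\log(n+N)}\big).
\]
\end{theorem}

The logarithm cannot be reduced, as diagonal matrices show. The
noncommutative Khintchine inequality \cite{LP} gives the bound
$C\sigma(X)\sqrt{\log(n+N)}$. For independent entries,
Theorem~\ref{theorem:gauss} is due to Bandeira and van Handel \cite{BvH}.
For arbitrary correlations, Bandeira and Boedihardjo \cite{BB} obtained
it with $C_\varepsilon(n+N)^\varepsilon$ in place of $\sqrt{\log(n+N)}$.
Bandeira, Boedihardjo and van Handel \cite{BBvH} obtained it with
$\log^{3/2}(n+N)$; their theory also identifies the leading term, which
we do not attempt. To our knowledge, it has been open whether the
exponent $1/2$ suffices.

By Talagrand's comparison theorem \cite{Ta}, Theorem~\ref{theorem:gauss}
extends to matrices whose linear forms are subgaussian relative to their
variances. It also yields Theorem~\ref{theorem:main} with exponent $1$ in
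place of $3/2$ when $X$ is unconditional in some basis (see the remark at
the end of Section~\ref{section:gauss}). Diagonal matrices with
independent exponential entries show that no smaller exponent is
possible. We have not been able to reach the exponent $1$ for all
log-concave matrices. Nor do we settle the optimal concentration
conjecture of Lata{\l}a and Wojtaszczyk \cite{LW}, which would extend
Paouris' inequality to all Lipschitz functions in all norms.

\smallskip

Let us describe the method. Apart from \eqref{eq:zhang}, log-concavity is
used only through the recently proved Kannan--Lov\'asz--Simonovits
conjecture (\cite{BKL}, Theorem~1.1, building on work of Song and Zhang;
see also \cite{BK}). It states that there is an absolute constant $C_0$
such that
\begin{equation}
\label{eq:kls}
\Var f(\xi)\leq C_0\,\E|\nabla f(\xi)|^2
\end{equation}
for every isotropic log-concave vector $\xi$ and every Lipschitz $f$.
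The exponential concentration that follows from \eqref{eq:kls} is too
weak for a net argument, so we proceed differently.

An eigenvector whose eigenvalue lies far outside the bulk of the spectrum
turns slowly when the matrix is perturbed, and a Poincar\'e inequality
forbids slow non-constant functions. This reasoning can fail only if
outlying eigenvectors are strongly coupled to each other. We measure the
coupling by a resolvent, and show that it is nearly deterministic and
that its mean obeys a quadratic inequality. In the Gaussian case we then
integrate by parts in the middle factor of $f(X)Xf(X)$. This replaces the
bound on the coupling by its square, and doing it twice gives the optimal
logarithm.

Several ingredients are borrowed. The combination of resolvents with the
Poincar\'e inequality goes back to Haagerup and Thorbj{\o}rnsen
\cite{HT}. Lemma~\ref{lemma:crossing} is a weighted form of the estimate
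used in \cite{BBvH} to bound Tropp's alignment parameter \cite{Tr2}. The
moment bound in Lemma~\ref{lemma:resolvent} is in the spirit of
\cite{ABY,HuT}, and the continuity argument there is familiar from proofs
of local laws.

\section{Proof of Theorems \ref{theorem:main} and \ref{theorem:isotropic}}

Both theorems will be deduced from a statement about symmetric matrices
which assumes nothing but a Poincar\'e inequality.

Let $S_d$ be the space of real symmetric $d\times d$ matrices, let
$\preceq$ be the semidefinite order, and let $\tr=d^{-1}\Tr$. Fix
$B_1,\dots,B_m\in S_d$, not all zero, and put
\[
\Phi(M)=\sum_kB_kMB_k,\qquad \sigma=\|\Phi(I)\|^{1/2},\qquad
v=\max_{|c|=1}\Big|\sum_kc_kB_k\Big|.
\]
The maximum is the same for real and for complex $c$. By duality,
$\sum_k|\Tr B_kM|^2\leq v^2|M|^2$ for every complex matrix $M$. Taking
$M=ae_s^T$ and summing over $s$ gives $\sigma^2\leq dv^2$.

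For a function $F$ on $S_d$, let $\partial_kF$ be its derivative in the
direction $B_k$. If $F$ is matrix-valued, put
$\Gamma(F)=\sum_k\partial_kF\,(\partial_kF)^*$. We say that a square
integrable random matrix $X\in S_d$ has property (P) if
\[
\Var f(X)\leq\E\sum_k(\partial_kf(X))^2
\quad\text{for all smooth Lipschitz } f:S_d\to\R .
\]
The Gaussian matrix $\sum_kg_kB_k$, where the $g_k$ are independent
$N(0,1)$ variables, has this property.

\begin{proposition}
\label{prop:poincare}
If $X$ has property {\rm (P)}, then
$\E\|X-\E X\|\leq C\big(\sigma+v\log^{3/2}(2d)\big)$.
\end{proposition}

Until the end of the proof of the proposition, $X$ has property (P) and,
without loss of generality, is centered. We fix
\[
\delta=10^{-5},\qquad r=\lceil10\log(3d)\rceil,\qquad
t_0=4\sigma/\sqrt\delta .
\]
Let $F=F(X)$ be a smooth Lipschitz complex matrix function. Applying (P)
to the real and imaginary parts of the coordinates of $F^*a$ gives
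\begin{equation}
\label{eq:matrixP}
\E FF^*\preceq(\E F)(\E F)^*+\E\,\Gamma(F).
\end{equation}
In particular $\E X^2\preceq\sigma^2I$. After smoothing the norm, (P) also
gives $\Var\|X\|\leq v^2$. By Chebyshev's inequality,
\begin{equation}
\label{eq:median}
\PP(\|X\|\geq a)\leq1/2\quad\text{implies}\quad\E\|X\|\leq a+2v .
\end{equation}
If $X=\sum_kg_kB_k$ and $F$ takes values in $S_d$, we also have
\begin{equation}
\label{eq:gaussmoment}
\big(\E\tr(F-\E F)^{2r}\big)^{1/2r}\leq
\frac\pi2\sqrt{2r}\,\big(\E\tr\Gamma(F)^r\big)^{1/2r}.
\end{equation}
Indeed, Pisier's inequality (\cite{Pi}, Theorem~2.2) bounds the left-hand
side by the same norm of $\frac\pi2\sum_kg_k'\partial_kF$, where $(g_k')$
is an independent copy of $(g_k)$. One then applies the noncommutative
Khintchine inequality
$\E\tr(\sum_kg_k'A_k)^{2r}\leq(2r-1)^r\tr(\sum_kA_k^2)^r$
(\cite{LP}, see also \cite{Tr2}).

Let $\lambda_i$ be the eigenvalues of $X$ and $z_i$ corresponding
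orthonormal eigenvectors. For smooth $h:\R\to\R$ write
$h[x,y]=(h(x)-h(y))/(x-y)$, with $h[x,x]=h'(x)$. Then
\begin{equation}
\label{eq:derivative}
\langle\partial_kh(X)z_i,z_j\rangle
=h[\lambda_i,\lambda_j]\,\langle B_kz_i,z_j\rangle .
\end{equation}
Put $w_{ij}=\sum_k\langle B_kz_i,z_j\rangle^2$. For every function $\psi$,
\[
\sum_jw_{ij}\psi(\lambda_j)=\langle\Phi(\psi(X))z_i,z_i\rangle,
\qquad\text{and in particular}\qquad \sum_jw_{ij}\leq\sigma^2 .
\]

Large eigenvalues will be detected by the functions
$h(x)=(1+e^{(a-x)/\theta})^{-1}$, where $a\in\R$ and $\theta>0$. For
$y\leq x$ and $t=\min(x,a)$ they satisfy
\begin{equation}
\label{eq:logistic}
0\leq h[x,y]\leq\frac{2h(x)}{\max(\theta,|t-y|)} .
\end{equation}
To see this, note that $h'=h(1-h)/\theta$. If $y\leq a$, then $h[x,y]$ is
at most $h(x)/\theta$ and at most $h(x)/(t-y)$. If $y>a$, then
$h(x)\geq1/2$ and
$h[x,y]\leq\theta^{-1}e^{-(y-a)/\theta}\leq1/\max(\theta,y-a)$.

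\begin{lemma}
\label{lemma:crossing}
For all complex $d\times d$ matrices $V,W$ and all $a\in\mathbb C^d$,
\[
\sum_k|\Phi(VB_kW)a|^2\leq v^4\,\|V\|^2\,\langle\Phi(W^*W)a,a\rangle .
\]
\end{lemma}

\noindent{\bf Proof:} Consider the linear map $L(M)=\Phi(VMW)a$. Each
coordinate of $L$ is a linear form in $M$, so the dual description of $v$
gives $\sum_k|L(B_k)|^2\leq v^2\sum_{q,s}|L(e_qe_s^T)|^2$. Let $c_{sl}$ be
the $s$-th coordinate of $WB_la$. Then
$L(e_qe_s^T)=(\sum_lc_{sl}B_l)Ve_q$, and therefore
\[
\sum_{q,s}|L(e_qe_s^T)|^2=\sum_s\Big|\Big(\sum_lc_{sl}B_l\Big)V\Big|^2
\leq v^2\|V\|^2\sum_{s,l}|c_{sl}|^2=v^2\|V\|^2\sum_l|WB_la|^2 .
\]
The last sum equals $\langle\Phi(W^*W)a,a\rangle$.
\qed

\begin{lemma}
\label{lemma:rare}
Let $M\in S_d$ be a bounded random matrix, and let $P$ be a random
orthogonal projection which commutes with $M$ and satisfies
$\|M(I-P)\|\leq\ell$. Then
\[
\tr(\E M)^2\leq2\|\E P\|\,\E\tr M^2+2\ell^2 .
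\]
\end{lemma}

\noindent{\bf Proof:} The matrix $A=\E MP$ is symmetric, and
$\|\E M-A\|\leq\ell$. By the Cauchy--Schwarz inequality,
\[
\tr A^2=\E\tr(MPA)\leq(\E\tr M^2)^{1/2}(\E\tr APA)^{1/2}
\leq\big(\|\E P\|\,\E\tr M^2\big)^{1/2}(\tr A^2)^{1/2}.
\]
Hence $\tr A^2\leq\|\E P\|\,\E\tr M^2$, and the lemma follows.
\qed

\medskip

The next lemma controls the coupling between outlying eigenvectors.

\begin{lemma}
\label{lemma:resolvent}
Let $\eta=\delta^{-1/4}v\,r^{1/2}$ and
$Q_t=\big((t-X)^2+\eta^2\big)^{-1}$. Then for every $t\geq t_0$,
\[
\sigma^2\|\E Q_t\|\leq\delta\qquad\text{and}\qquad
\PP\big(\|\Phi(Q_t)\|>300\,\delta\big)\leq d\,e^{-2r}.
\]
If $X=\sum_kg_kB_k$, the same holds with $\eta=\delta^{-1/4}v\,r^{1/4}$.
\end{lemma}

\noindent{\bf Proof:} Put $s(t)=\sigma^2\|\E Q_t\|$. We shall show that if
$t\geq t_0$ and $s(t)\leq\delta$, then the probability estimate holds and
$s(t)\leq\delta/2$. Since $s$ is continuous and tends to $0$ at infinity,
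this proves the lemma.

Fix such a $t$. Let $G=(t+i\eta-X)^{-1}$, $Q=Q_t=GG^*=G^*G$ and
$Y=\Phi(Q)$. Then $Y\succeq0$ and $\|\E Y\|\leq s(t)\leq\delta$. We have
$\partial_kG=GB_kG$, hence $\partial_kY=\Phi(GB_kQ)+\Phi(QB_kG^*)$. Since
$\|G\|\leq\eta^{-1}$ and $Q^2\preceq\eta^{-2}Q$,
Lemma~\ref{lemma:crossing} gives
\begin{equation}
\label{eq:selfbound}
\Gamma(Y)\preceq4v^4\eta^{-4}\,Y .
\end{equation}
We claim that $y=(\E\tr Y^{2r})^{1/2r}$ is at most $100\delta$.

In the general case $r^2v^4\eta^{-4}=\delta$. For $\alpha,\beta\geq0$,
convexity gives
\[
\Big(\frac{\alpha^r-\beta^r}{\alpha-\beta}\Big)^2
\leq r^2\,\frac{\alpha^{2r-2}+\beta^{2r-2}}2 .
\]
Computing in an eigenbasis of $Y$ and using \eqref{eq:selfbound}, we get
\[
\tr\Gamma(Y^r)\leq r^2\tr\big(Y^{2r-2}\Gamma(Y)\big)
\leq4\delta\tr Y^{2r-1}.
\]
The spectral projection $P$ of $Y$ corresponding to $(16\delta,\infty)$
satisfies $P\preceq Y/(16\delta)$, so $\|\E P\|\leq1/16$. Now
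\eqref{eq:matrixP} and Lemma~\ref{lemma:rare}, both applied to $Y^r$, give
\[
y^{2r}\leq\tfrac18y^{2r}+2(16\delta)^{2r}+4\delta y^{2r-1}.
\]
This is impossible for $y>100\delta$.

In the Gaussian case $rv^4\eta^{-4}=\delta$. Then \eqref{eq:gaussmoment}
and \eqref{eq:selfbound} give $y\leq\delta+\pi\sqrt{2\delta y}$, which is
again impossible for $y>100\delta$. This proves the claim. By Markov's
inequality, $\PP(\|Y\|>300\delta)\leq d\,3^{-2r}\leq de^{-2r}$.

It remains to improve the bound on $s(t)$. Since $\Gamma(G)=GYG^*$,
inequality \eqref{eq:matrixP} reads
\[
\E Q\preceq(\E G)(\E G)^*+\E\,GYG^* .
\]
We have $(t+i\eta)G=I+XG$ and
$\|\E XG\|^2\leq\|\E X^2\|\,\|\E Q\|\leq1$, so $\|\E G\|\leq2/t$. On the
event $\|Y\|\leq300\delta$ we have $GYG^*\preceq300\delta\,Q$, and always
$\sigma^2\|GYG^*\|\leq\sigma^4\eta^{-4}\leq d^2$. Therefore
\[
s(t)\leq4\sigma^2/t^2+300\delta^2+d^3e^{-2r}
\leq\delta/4+300\delta^2+3^{-20}\leq\delta/2 ,
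\]
as required.
\qed

\medskip

\noindent{\bf Proof of Proposition~\ref{prop:poincare}:} Take
$\eta=\delta^{-1/4}vr^{1/2}$ and $a=t_0+r\eta$, and let
$h(x)=(1+e^{(a-x)/\eta})^{-1}$. Thus $h\leq e^{-r}$ on $(-\infty,t_0]$.
We estimate $u=\E\tr h(X)^2$ by \eqref{eq:matrixP}.

The spectral projection $P$ of $X$ corresponding to $[t_0,\infty)$
satisfies $\|\E P\|\leq\sigma^2/t_0^2=\delta/16$. By
Lemma~\ref{lemma:rare},
\[
\tr(\E h(X))^2\leq\delta u/8+2e^{-2r}.
\]

If $|t-t'|\leq\eta/2$, then $Q_t\preceq2Q_{t'}$. So
Lemma~\ref{lemma:resolvent}, used at the points $t_0+j\eta$ for
$0\leq j\leq r$, provides an event $\Omega$ with
$\PP(\Omega^c)\leq(r+1)de^{-2r}$ on which $\|\Phi(Q_t)\|\leq1/100$ for all
$t\in[t_0,a]$. By \eqref{eq:derivative},
\[
\tr\Gamma(h(X))=\frac1d\sum_{i,j}h[\lambda_i,\lambda_j]^2w_{ij}
\leq\frac2d\sum_i\ \sum_{j:\,\lambda_j\leq\lambda_i}
h[\lambda_i,\lambda_j]^2w_{ij}.
\]
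Suppose that $\Omega$ holds and $\lambda_i\geq t_0$. By
\eqref{eq:logistic} with $t=\min(\lambda_i,a)$, the inner sum is at most
\[
8h(\lambda_i)^2\langle\Phi(Q_t)z_i,z_i\rangle\leq0.08\,h(\lambda_i)^2 .
\]
If $\lambda_i<t_0$, the inner sum is at most
$4e^{-2r}\sigma^2/\eta^2\leq4de^{-2r}$. On $\Omega^c$ we use
$\tr\Gamma(h(X))\leq\sigma^2/\eta^2\leq d$. Altogether,
\[
u\leq(0.16+\delta/8)\,u+\big(2+8d+(r+1)d^2\big)e^{-2r}.
\]
Since $r\geq11$, this gives $u\leq d^2e^{-r}$. As $h\geq1/2$ on
$[a,\infty)$, we obtain
$\PP(\max_i\lambda_i\geq a)\leq4du\leq1/4$.

The same bound holds for $-X$. By \eqref{eq:median},
$\E\|X\|\leq a+2v\leq C(\sigma+vr^{3/2})$.
\qed

\medskip

\noindent{\bf Proof of Theorem~\ref{theorem:main}:} We may assume that $X$
is not identically zero. Write $X=\sum_k\xi_kA_k$, where the $A_k$ are
fixed matrices and $\xi$ is an isotropic log-concave vector. For an
$n\times N$ matrix $A$ put
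\[
\widetilde A=\begin{pmatrix}0&A\\A^T&0\end{pmatrix}\in S_{n+N}.
\]
By \eqref{eq:kls}, $\widetilde X$ has property (P) with
$B_k=\sqrt{C_0}\,\widetilde A_k$. For these matrices
$\sigma^2=C_0\sigma(X)^2$ and $v^2=2C_0v(X)^2$. Since
$\|\widetilde X\|=\|X\|$, Proposition~\ref{prop:poincare} gives
\[
\E\|X\|\leq C\big(\sigma(X)+v(X)\log^{3/2}(n+N)\big),
\]
and \eqref{eq:zhang} completes the proof.
\qed

\medskip

\noindent{\bf Proof of Theorem~\ref{theorem:isotropic}:} Let
$S=(XX^T)^{1/2}$. It is the upper left block of
$(\widetilde X^2)^{1/2}$. The map $M\mapsto(M^2)^{1/2}$ is $1$-Lipschitz
on $S_{n+N}$ in the Hilbert--Schmidt norm, so $S$ is a
$\sqrt2$-Lipschitz function of $X$. By \eqref{eq:kls}, $S$ has property
(P), where the $B_k$ are the elements of an orthonormal basis of $S_n$
multiplied by $\sqrt{2C_0}$. Here $v^2=2C_0$ and $\sigma^2\leq2C_0n$.
Proposition~\ref{prop:poincare} gives
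\[
\E\|S-\E S\|\leq C\big(\sqrt n+\log^{3/2}(2n)\big)\leq C\sqrt n .
\]
The function $\|S-\E S\|$ is also $\sqrt2$-Lipschitz in $X$. By
\eqref{eq:kls} and \cite{GM}, it exceeds its mean by $\tau$ with
probability at most $Ce^{-c\tau}$. Hence, for $t\geq1$,
\[
\PP\big(\|S-\E S\|\geq Ct\sqrt n\big)\leq\exp(-t\sqrt n).
\]

It remains to locate $\E S$. By isotropy $\E S^2=NI$, and by
\eqref{eq:matrixP} we have $0\preceq\E S^2-(\E S)^2\preceq2C_0n\,I$. So
every eigenvalue $\lambda$ of $\E S$ is nonnegative and satisfies
$|\lambda^2-N|\leq2C_0n$. Thus
$|\lambda-\sqrt N|\leq2C_0n/\sqrt N\leq2C_0\sqrt n$. This proves the
first assertion. The second follows by taking $t=1$ and squaring the
singular values.
\qed

\medskip

\noindent{\bf Remark.} The first half of this proof applies to any
isotropic log-concave vector $\xi$, of any dimension, and any map $F$ into
$S_n$ which is $1$-Lipschitz for the Hilbert--Schmidt norm. It gives
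$\E\|F(\xi)-\E F(\xi)\|\leq C\sqrt n$.

\section{Proof of Theorem \ref{theorem:gauss}}
\label{section:gauss}

Passing from $X$ to $\widetilde X$, we may assume that
$X=\sum_kg_kB_k\in S_d$. We keep the notation of the previous section. By
homogeneity we may also assume that
\[
\sigma+v\sqrt r=\rho,
\]
where $\rho<1$ is a small absolute constant. The constants $C$ below do
not depend on $\rho$, and we shall decrease $\rho$ finitely many times. In
view of \eqref{eq:median} and the symmetry of $X$, it suffices to prove
that
\begin{equation}
\label{eq:goal}
\PP\big(\max_i\lambda_i\geq9\big)\leq1/4 .
\end{equation}

For $l=0,1,2$ fix a smooth function $\phi_l:\R\to[0,1]$ which equals $1$
on $[2+2l,14-2l]$ and vanishes outside $[1+2l,15-2l]$. Put
\[
f_l=\phi_l(X),\qquad m_l=\|\Phi(f_l^2)\|\leq\sigma^2 .
\]
Let $\phi$ be smooth with compact support. Applying Fourier inversion to
$\phi'$ in the formula $\phi[x,y]=\int_0^1\phi'(sx+(1-s)y)\,ds$, we can
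write
\begin{equation}
\label{eq:fourier}
\phi[x,y]=\int e^{i\alpha x}e^{i\beta y}\,d\nu(\alpha,\beta)
\end{equation}
with a finite complex measure $\nu$. By \eqref{eq:derivative}, it follows
that $\partial_k\phi(X)=\int e^{i\alpha X}B_ke^{i\beta X}\,d\nu$. We use
this only for finitely many fixed functions, so the total variations of
the measures involved are absolute constants.

\begin{lemma}
\label{lemma:fluctuation}
For $l=0,1$ we have
$\PP\big(m_l>\sigma^2\|\E f_l^2\|+r^{-1/2}\big)\leq de^{-2r}$.
\end{lemma}

\noindent{\bf Proof:} Let $F=\Phi(f_l^2)$. Then
$\partial_kF=\int\Phi(e^{i\alpha X}B_ke^{i\beta X})\,d\nu$, where $\nu$
corresponds to $\phi_l^2$. Lemma~\ref{lemma:crossing} and the triangle
inequality give $\Gamma(F)\preceq Cv^4\sigma^2I$. By
\eqref{eq:gaussmoment},
\[
\big(\E\tr(F-\E F)^{2r}\big)^{1/2r}\leq C\sqrt r\,v^2\sigma
\leq C\rho^3r^{-1/2}\leq r^{-1/2}/3 .
\]
Since $\|\E F\|\leq\sigma^2\|\E f_l^2\|$, Markov's inequality completes
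the proof.
\qed

\medskip

The point of the next lemma is that $m_{l-1}$ appears squared.

\begin{lemma}
\label{lemma:square}
Let $l\in\{1,2\}$, and let $W=W(X)$ be a smooth bounded Lipschitz function
with positive semidefinite values in $S_d$. Then
\[
\frac34\,\E\tr(Wf_l^2)\leq C\,\E\big(m_{l-1}^2\tr W\big)
+\E\sum_k\tr\big(\partial_kW\,f_lB_kf_l\big).
\]
\end{lemma}

\noindent{\bf Proof:} Write $\phi=\phi_l$, $f=f_l$ and
$\chi=\phi_{l-1}^2$. Since $\phi$ is supported in $[1,\infty)$, we have
$f^2\preceq fXf$. Gaussian integration by parts in the middle factor gives
\begin{equation}
\label{eq:parts}
\E\tr(Wf^2)\leq\E\tr(WfXf)
=\E\sum_k\tr(\partial_kW\,fB_kf)+2\,\E\tr(WRf),
\end{equation}
where $R=\sum_k(\partial_kf)B_k$. Here the two terms in which $f$ is
differentiated are equal, by transposition.

Fix a smooth function $\psi$ with $\psi(t)=1/t$ for $|t|\geq1$. Both
$\psi$ and $\psi'$ are square integrable, so $\psi$ is the Fourier
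transform of an integrable function. Hence $\psi(x-y)$ also has a
representation of the form \eqref{eq:fourier}. If $\chi(y)\neq1$, then $y$
is at distance at least $1$ from the support of $\phi$. Consequently
\[
\phi[x,y]=\phi(x)\,\psi(x-y)\,(1-\chi(y))+\phi[x,y]\,\chi(y).
\]
It follows that $R=fA+A'$, where
\[
A=\int e^{i\alpha X}\,\Phi\big(e^{i\beta X}(I-\chi(X))\big)\,d\nu_1,\qquad
A'=\int e^{i\alpha X}\,\Phi\big(e^{i\beta X}\chi(X)\big)\,d\nu_2 .
\]
By the Cauchy--Schwarz inequality, $\|\Phi(VUV)\|\leq\|\Phi(V^2)\|$
whenever $V\in S_d$ and $\|U\|\leq1$. Thus $\|A\|\leq C\sigma^2$ and
$\|A'\|\leq Cm_{l-1}$. For small $\rho$ we get
\begin{align*}
2|\tr(WRf)|&\leq C\sigma^2\tr(Wf^2)
+Cm_{l-1}\big(\tr W\cdot\tr(Wf^2)\big)^{1/2}\\
&\leq\tfrac14\tr(Wf^2)+Cm_{l-1}^2\tr W .
\end{align*}
Substituting this into \eqref{eq:parts} proves the lemma.
\qed

\medskip

\noindent{\bf Proof of Theorem~\ref{theorem:gauss}:} We start from the
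Gaussian case of Lemma~\ref{lemma:resolvent}. For small $\rho$ we have
$t_0\leq1$ and $\eta=\delta^{-1/4}vr^{1/4}\leq r^{-1/4}$. Since
$\eta\leq1$,
\[
f_0^2\preceq2\eta\int_1^{15}Q_t\,dt,
\qquad\text{so}\qquad
\sigma^2\|\E f_0^2\|\leq28\,\delta\eta\leq r^{-1/4}.
\]
By Lemma~\ref{lemma:fluctuation},
$\E m_0^2\leq4r^{-1/2}+de^{-2r}\leq5r^{-1/2}$.

Next we apply Lemma~\ref{lemma:square} with $l=1$ and a constant rank-one
matrix $W$. This gives $\|\E f_1^2\|\leq Cr^{-1/2}$, and hence
$\sigma^2\|\E f_1^2\|\leq r^{-1/2}$ for small $\rho$. By
Lemma~\ref{lemma:fluctuation} again,
\begin{equation}
\label{eq:m1}
\PP\big(m_1>2r^{-1/2}\big)\leq de^{-2r}.
\end{equation}

For the second application of Lemma~\ref{lemma:square}, let
\[
h(x)=\big(1+e^{r(9-x)}\big)^{-1}+re^{-r}.
\]
Then $0<h\leq2$, and
\begin{equation}
\label{eq:hbound}
0\leq h[x,y]\leq2h(x)\big(r\phi_2(y)^2+1\big)\qquad\text{for }y\leq x .
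\end{equation}
For $x\geq8$ this follows from \eqref{eq:logistic}, because
$\min(x,9)\in[8,9]$ and $\phi_2=1$ on $[7,10]$. For $x<8$,
\eqref{eq:logistic} gives $h[x,y]\leq2re^{-r}\leq2h(x)$. Put
\[
u=\E\tr h(X),\qquad T=\E\tr\big(h(X)\Phi(f_2^2)\big).
\]
We shall bound each of these two quantities in terms of the other.

The function $h_0=h-re^{-r}$ satisfies $xh_0(x)\geq8h_0(x)-e^{-r}$ for all
$x$. Integration by parts, \eqref{eq:derivative} and \eqref{eq:hbound}
give
\[
8u-9re^{-r}\leq\E\tr\big(Xh_0(X)\big)
=\E\,\frac1d\sum_{i,j}h[\lambda_i,\lambda_j]\,w_{ij}
\leq4(rT+\sigma^2u).
\]
Therefore
\begin{equation}
\label{eq:uT}
u\leq rT+3re^{-r}.
\end{equation}

Now take $l=2$ and $W=\Phi(h(X))$ in Lemma~\ref{lemma:square}. Then
$\E\tr(Wf_2^2)=T$ and $\tr W\leq\sigma^2\tr h(X)$. By \eqref{eq:m1},
\[
\E\big(m_1^2\tr W\big)\leq\rho^2\big(4u/r+2de^{-2r}\big).
\]
To estimate the last term in Lemma~\ref{lemma:square}, put
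$D_k=\Phi(f_2B_kf_2)\in S_d$. By Lemma~\ref{lemma:crossing},
$\sum_kD_k^2\preceq v^4\Phi(f_2^2)$. Moreover,
\[
\sum_k\tr\big(\partial_kW\,f_2B_kf_2\big)
=\frac1d\sum_{i,j}h[\lambda_i,\lambda_j]
\sum_k\langle B_kz_i,z_j\rangle\langle D_kz_i,z_j\rangle .
\]
The summand is symmetric in $i$ and $j$. By \eqref{eq:hbound} and the
Cauchy--Schwarz inequality, the expectation of this expression is at most
\begin{align*}
&4\Big(\E\,\frac1d\sum_{i,j}h(\lambda_i)
\big(r\phi_2(\lambda_j)^2+1\big)^2w_{ij}\Big)^{1/2}
\Big(\E\,\frac1d\sum_{i,k}h(\lambda_i)|D_kz_i|^2\Big)^{1/2}\\
&\qquad\leq4\big(2r^2T+2\sigma^2u\big)^{1/2}\big(v^4T\big)^{1/2}
\leq6rv^2\,T+3v^2\sigma\,(u+T).
\end{align*}
Since $rv^2\leq\rho^2$, this is at most $T/4+3\rho^3u/r$ for small $\rho$.
Lemma~\ref{lemma:square} now gives $T\leq C\rho^2(u/r+de^{-2r})$.
Decreasing $\rho$ for the last time, we obtain
\[
rT\leq u/2+rde^{-2r}.
\]
Together with \eqref{eq:uT} this yields $u\leq8re^{-r}$. Since $h\geq1/2$
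on $[9,\infty)$,
\[
\PP\big(\max_i\lambda_i\geq9\big)\leq2du\leq16\,d\,re^{-r}
\leq16\,d\,(3d)^{-5}<1/4 .
\]
This is \eqref{eq:goal}, and the theorem is proved.
\qed

\medskip

\noindent{\bf Remark.} Let $X=\sum_{k\leq m}\xi_kA_k$, where the $A_k$ are
linearly independent and $\xi$ is isotropic, log-concave and
unconditional. Then
\[
\E\|X\|\leq C\big(\sigma(X)+v(X)\log(n+N)\big).
\]
Indeed, put $B_k=\widetilde A_k$ and $d=n+N$, so that $m\leq d^2$. By
Lata{\l}a's comparison theorem \cite{La}, at the cost of a constant we may
replace the $\xi_k$ by independent symmetric exponential variables. We
write these as $\sqrt{E_k}\,g_k$, with $E_k$ standard exponential.
Conditionally on $(E_k)$ the matrix is Gaussian, with parameters
$\|\sum_kE_kB_k^2\|^{1/2}$ and at most $v\max_k\sqrt{E_k}$.

We have $\E\max_kE_k\leq1+2\log d$. For $\theta=1/(2v^2)$ we also have
\[
\E\exp(\theta E_kB_k^2)=(I-\theta B_k^2)^{-1}\preceq\exp(2\theta B_k^2),
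\]
so the matrix Laplace transform method \cite{Tr1} gives
$\E\|\sum_kE_kB_k^2\|\leq2\sigma^2+2v^2\log d$. It remains to apply
Theorem~\ref{theorem:gauss}.

\end{document}
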